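\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ceil}[1]{\lceil #1 \rceil}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\begin{document}

\title{Optimal Error Rates for Multiparty Interactive Coding:\\ Adaptivity Helps Exponentially}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a factor $1+o(1)$, the largest fraction of adversarial errors under which $m$ parties can hold a conversation over a shared channel.

\smallskip

With a fixed order of speaking this fraction is at most $1/m$, since the adversary can overwrite the party that speaks least. Ghaffari, Haeupler and Sudan [STOC'14] introduced a model in which parties choose adaptively whether to speak or to listen. For two parties this improves the tolerable error rate by a factor of at most $5/4$. We show that for many parties the improvement is exponential. Over an alphabet of size $q$ the maximum tolerable error rate is
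\[
\frac{1-1/q\pm o(1)}{\ln m}.
\]
If the parties share randomness that is hidden from the adversary, it is $\frac12(1-1/q)\pm o(1)$.

\smallskip

The first threshold is attained by a deterministic scheme of constant communication rate, even over the binary alphabet. The scheme simulates every protocol, including those in which the next speaker depends on the transcript. It runs in polynomial time given a public table that is sampled once. The matching impossibility results allow randomization, list decoding and any number of rounds, and hold even when each party has just one bit to announce.
\end{abstract}

\section{Introduction}

An interactive coding scheme turns a protocol written for a noiseless channel into one that survives errors. Schulman~\cite{Sch92,Sch96} showed that two parties can survive a constant fraction of errors while lengthening their conversation by only a constant factor. Braverman and Rao~\cite{BR11} found the optimal fraction of adversarial errors, $1/4$, for schemes with a fixed order of speaking.

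Ghaffari, Haeupler and Sudan~\cite{GHS14} asked how much is gained by \emph{adaptivity}, that is, by letting each party decide from what it has heard whether to speak or to listen. They defined a model for this and gave a scheme tolerating error rates up to $2/7$; constant communication rate was achieved in~\cite{GH14}. Efremenko, Kol and Saxena raised the error rate to $7/24$~\cite{EKS20} and proved that it cannot exceed $5/16$~\cite{EKS21}. For two parties, then, the gain is small.

For $m$ parties a fixed order of speaking is far more costly. Some party speaks in at most a $1/m$ fraction of the rounds, and the adversary can overwrite all that it says. Multiparty interactive coding began with the work of Rajagopalan and Schulman~\cite{RS94} on random noise. For adversarial noise in point-to-point networks, Jain, Kalai and Lewko~\cite{JKL15} achieved error rate $\Theta(1/m)$ at constant communication rate. Later schemes improve the load balance, topology, synchrony or efficiency~\cite{LV15,HS16,CGH19,GKR19}, with error rates that are again $O(1/m)$. Different guarantees are known for private links and protocols of variable length~\cite{ADHS17}, and for specific tasks on radio channels where interference is detectable~\cite{GGN06}.

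The model of~\cite{GHS14} was motivated by shared media such as wireless channels, and it makes sense for any number of parties. Efremenko, Kol and Saxena~\cite{EKS18} studied this multiparty model under \emph{random} noise. They showed that adaptivity gives constant-rate simulations of protocols with a fixed order of speaking; for general adaptive protocols this is impossible~\cite{EKPS25}. Under \emph{adversarial} noise we know of no earlier scheme in this model, at any communication rate, that tolerates more than an $O(1/m)$ fraction of errors.

In this work we show that the maximum tolerable error rate is $(1-1/q\pm o(1))/\ln m$ for every alphabet size $q$. It is attained deterministically and at a communication rate independent of $m$. We also settle the list decoding and shared randomness settings of~\cite{GHS14} for large $m$. List decoding leaves the threshold unchanged, while shared randomness raises it to a constant. Our results are asymptotic in $m$ and do not determine the two-party constant.

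\paragraph{Organization}
Section~\ref{sec:model} defines the model, and Section~\ref{sec:overview} states the results and explains the ideas. Section~\ref{sec:exchange} proves the main impossibility result. Section~\ref{sec:scheme} presents and analyzes the coding scheme, assuming a table whose existence is shown in Section~\ref{sec:table}. Section~\ref{sec:shared} treats shared randomness. The appendix proves two standard lemmas.

\section{Settings for Interactive Coding with Many Parties}\label{sec:model}

There are $m$ parties and a channel with an alphabet $\Sigma$ of size $q\ge2$. Throughout,
\[
\theta=1-1/q \qquad\text{and}\qquad H_k=1+\tfrac12+\dots+\tfrac1k .
\]
A protocol for the channel has a fixed number $N$ of rounds. In each round each party decides, from its input and the symbols it has received, either to listen or to send a symbol. A party that sends receives nothing. A round is \emph{solo} if exactly one party sends.

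The adversary sees who sends what, and then chooses the symbol received by each listener. A solo round counts as one \emph{error} if some listener receives a symbol other than the one sent. In all other rounds the adversary's choices are free of charge. At \emph{error rate} $\rho$ it may cause at most $\rho N$ errors. For $m=2$ this is exactly the model of~\cite{GHS14}. A protocol is \emph{non-adaptive} if every round has one sender, fixed in advance.

The protocols we simulate are noiseless \emph{blackboard protocols}. In each of $n$ rounds the transcript so far determines a speaker, who announces one bit. A scheme \emph{simulates} such a protocol at error rate $\rho$ if, for all inputs and all adversaries, every party outputs the noiseless transcript. In \emph{list decoding} each party outputs a list that must contain the transcript. Randomized schemes may fail with some probability. Their coins are private, except in the \emph{shared randomness} setting~\cite{FGOS13}, where all parties know a random string that the adversary does not.

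\paragraph{Discussion of the model.}
Errors are counted by rounds, as is natural for a jammer on a shared medium. If each of the $m-1$ receptions in a round were counted separately, a $1/(m-1)$ fraction would suffice to deafen one party, and no scheme could do better. Our schemes allow a corrupted round to sound different to every listener. Our main impossibility result uses an adversary that gives all listeners the same symbol.

As in~\cite{GHS14,EKS18}, silence and collisions carry no information. Our schemes therefore also work on channels where these events can be detected. The impossibility results do depend on this convention.

\section{Overview}\label{sec:overview}

\subsection{Adaptivity}

Our main result is the following coding scheme.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is an $m_0$ such that the following holds for all $m\ge m_0$, $q\ge2$ and $n\ge1$. There is a deterministic scheme over an alphabet of size $q$ that simulates every $n$-round protocol among $m$ parties at error rate $(1-\eps)\theta/\ln m$. It uses $O(n)$ rounds, where the constant depends only on $\eps$.

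The parties run in time polynomial in $m$ and $n$, given oracle access to the protocol and a public table. The table can be sampled in expected polynomial time, and with probability at least $0.99$ it works for all protocols, inputs and adversaries at once.
\end{theorem}

The table is known to the adversary, so it is part of the description of the scheme and not a shared secret. The matching impossibility result concerns the \emph{Exchange Problem}, in which each party holds one bit and all parties must learn all $m$ bits.

\begin{theorem}\label{thm:lower}
Let $0<\eps\le1$ and let $m$ be sufficiently large in terms of $\eps$. At error rate $(1+\eps)\theta/\ln m$, every protocol for the Exchange Problem fails with probability at least $\eps/5$ for some input and adversary. This holds for any alphabet size and number of rounds, even with private coins and lists of size $m$.
\end{theorem}

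\paragraph{Where the Logarithm Comes From}
Suppose that a leader broadcasts what it believes everyone has said. This broadcast is easy to protect, since it has only one sender. A party that was impersonated now knows it. If the other parties keep quiet, that party can use the whole channel to object, and silencing it is no longer cheap. (Letting only the misheard parties speak is also useful against random noise~\cite{EKS18}.)

The adversary responds by impersonating several parties, so that their objections collide. With $k$ objectors each should speak with probability about $1/k$, but nobody knows $k$. The parties must therefore divide their time among about $\ln m$ scales, of which only one is useful. This is the logarithm familiar from radio broadcast~\cite{BGI92,ABLP91} and unique coverage~\cite{DFHS06}. The factor $\theta$ is the cost of replacing a lone objector's symbols by random ones.

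\paragraph{Other Settings}
With shared randomness the parties can authenticate their messages. The leader then knows whom it has failed to hear, and can give that party the channel.

\begin{theorem}\label{thm:shared}
Let $0<\eps\le1$. With shared randomness, every $n$-round protocol can be simulated at error rate $(1-\eps)\theta/2$ with failure probability at most $1/(mn)$. The scheme uses $O_\eps(n\log(mn))$ rounds, and only $O_\eps(n)$ rounds over a sufficiently large alphabet of $O_\eps(\log(mn))$-bit symbols. Conversely, the conclusion of Theorem~\ref{thm:lower} holds for protocols with shared randomness at error rate $(1+\eps)\theta/2$.
\end{theorem}

\begin{table}[h]
\centering
\begin{tabular}{l|c|c|c|c|}
 & unique dec.\ (UD) & list dec.\ (LD) & UD, shared rand. & LD, shared rand.\\ \hline
Non-adaptive & $\le 1/m$ & $\le 1/m$ & $\le 1/m$ & $\le 1/m$\\ \hline
Adaptive & $\theta/\ln m$ & $\theta/\ln m$ & $\theta/2$ & $\theta/2$\\ \hline
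\end{tabular}
\caption{Tolerable error rates for $m$ parties. The first row follows from overwriting the party that speaks least. The second row is proved here and is tight up to a factor $1+o(1)$ as $m\to\infty$.}
\end{table}

The Invariability Hypothesis of~\cite{GHS14} predicts that the tolerable error rate of a setting does not depend on the protocol being simulated or on the resources allowed. Theorems~\ref{thm:main} and~\ref{thm:lower} establish its many-party analogue for adaptive unique and list decoding, up to a factor $1+o(1)$ and with the table as advice.

\subsection{From a Natural Strategy to an Optimal Scheme}

We start from the rewind-if-error strategy of~\cite{Sch92}, directed by a leader as in~\cite{JKL15}. The leader keeps a tentative transcript and announces its changes with a tree code. In each iteration it asks for objections. If there is one it rewinds, and otherwise it appends a block of $b=\Theta(\ln^5m)$ bits. Three obstacles separate this outline from Theorem~\ref{thm:main}.

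\paragraph{Forged Objections}
When nobody speaks, the adversary can forge an objection for free. Objectors must therefore state their names, and the names must be checked. There is a forged name for each scale, so asking the named parties one by one, each for long enough to be robust, would take as long as the objections themselves. We instead let the named parties contend a second time. There are only polylogarithmically many of them, so this second contention has only $O(\log\log m)$ scales. It is both shorter and much more robust than the first.

\paragraph{The Cost of Rewinding}
The usual analysis of rewinding loses a factor of two, since every bad iteration has to be undone by a good one. We rewind $1/\eps$ blocks at a time. We can afford this because causing an unnecessary rewind, or corrupting a block, costs the adversary much more than hiding an objection. To make blocks that hard to corrupt, we produce them with a smaller copy of the same scheme. This works because at most $b$ parties speak in a block.

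\paragraph{Determinism}
The adversary knows the contention schedule and controls who objects. An iteration of polylogarithmic length cannot handle every set of objectors, so we amortize. As long as recent faults are rare, the set of objectors changes slowly. There are then few possible sequences of such sets, and one random schedule serves all of them in most iterations. When recent faults are frequent, a second test finds one by sampling positions with probability inversely proportional to their age. This test also needs only $O(\log\log m)$ scales.

\section{Results for the Exchange Problem}\label{sec:exchange}

\subsection{Isolating One Party}

A \emph{harmonic subset} of $[M]$ is drawn by choosing a size $s\in[M]$ with probability $1/(sH_M)$ and then a uniformly random subset of that size. The following elementary identity gives the constant in both Theorem~\ref{thm:main} and Theorem~\ref{thm:lower}.

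\begin{lemma}\label{lem:harmonic}
If $F$ is a harmonic subset of $[M]$ and $A\subseteq[M]$ is nonempty, then $\Pr[|F\cap A|=1]=1/H_M$.
\end{lemma}
\begin{proof}
Order $[M]$ at random and let $T$ be the rank of the first element of $A$. By symmetry, the first $s$ elements contain exactly one element of $A$ with probability $s\Pr[T=s]$. Multiply by $1/(sH_M)$ and sum over $s$.
\end{proof}

The adversary will attack a \emph{victim set} $K$. This is a harmonic subset of $[m]$ conditioned on $\ln^2m\le|K|\le m/\ln^2m$. Let $D$ be the sum of $1/s$ over these sizes, so that $D=(1-o(1))\ln m$. The conditioning event has probability $D/H_m$. Hence, for every $A\subseteq[m]$ and every $i\in[m]$,
\begin{equation}\label{eq:victim}
\Pr[|K\cap A|=1]\le \frac1D \qquad\text{and}\qquad \Pr[i\in K]\le\frac1{\ln^2m}.
\end{equation}

\subsection{Impossibility of Tolerating Error Rate $(1+\eps)\theta/\ln m$}

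\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $x,y\in\{0,1\}^m$ be independent and uniform. Run the protocol on input $y$, delivering the same symbol $w_t$ to all listeners in round $t$. If the round is solo, $w_t$ is the symbol sent. Otherwise it is a fresh uniform symbol. Call this the \emph{reference execution}, and let $R_t$ be its set of senders in round $t$.

For each $i$, also run a \emph{shadow} of party $i$. It has input $x_i$ and independent coins, and receives $w_t$ whenever it listens in round $t$. Shadows do not affect the reference execution. Let $S_t$ be the set of shadows that send in round $t$. Finally, draw a victim set $K$ independently of all this.

In the real execution, the parties in $K$ are the shadows and the others are the reference parties. The adversary delivers $w_t$ to every listener. It can compute $w_t$ online by running the reference copies of the parties in $K$ itself. The real senders in round $t$ are $(R_t\setminus K)\cup(S_t\cap K)$.

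Let $X$ be the number of errors, ignoring the budget for now. Condition on $R_t$ and $S_t$, which are independent of $K$, and apply~\eqref{eq:victim}.
\begin{itemize}
\item If $R_t=\emptyset$, the real round is solo with probability at most $1/D$. The fresh symbol $w_t$ then differs from the one sent with probability $\theta$.
\item If $R_t=\{i\}$, an error requires $i\in K$. Otherwise $i$ is a real sender and its symbol is $w_t$.
\item If $R_t$ contains distinct parties $i$ and $j$, the real round is solo only if $i\in K$ or $j\in K$.
\end{itemize}
For large $m$ we have $2/\ln^2m\le\theta/D$, so $\E[X]\le\theta N/D$. By Markov's inequality,
\[
\Pr\Big[X\le\frac{(1+\eps)\theta N}{\ln m}\Big]\ \ge\ 1-\frac{1+o(1)}{1+\eps}\ \ge\ \frac\eps2-o(1).
\]

The first party outside $K$ outputs the same list as in the reference execution. Given $K$, this list is independent of the real input bits $(x_i)_{i\in K}$. It therefore contains the real input with probability at most $m2^{-\ln^2m}=o(1)$. An adversary that follows this strategy as long as its budget permits causes failure with probability at least $\eps/2-o(1)\ge\eps/5$. By averaging, this also holds for some fixed $x$, $y$ and $K$.
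\end{proof}

\section{An Optimal Coding Scheme with $O(n)$ Rounds}\label{sec:scheme}

\subsection{Protocols in Canonical Form and Standard Codes}

We view an $n$-round protocol as a binary tree. Each node has a publicly known \emph{owner}, whose input determines a \emph{preferred bit} at that node. Party $1$ is the \emph{leader}. We make the tree infinite by giving all nodes of depth at least $n$ to the leader, with preferred bit $0$.

Let $\pi$ be any binary string. Position $k$ of $\pi$ is owned by the owner of the node $\pi_{<k}$. It is \emph{faulty} if $\pi_k$ is not the preferred bit at that node. An owner who knows $\pi$ knows which of its own positions are faulty. If none of the first $n$ positions is faulty, they form the noiseless transcript. The \emph{age} of position $k$ is $|\pi|+1-k$.

A protocol \emph{with $M$ names} also assigns to position $k$ a publicly known name in $[M]$, depending only on $\pi_{<k}$. Positions of one string that have the same name must have the same owner, whom we call the owner of the name. We use two such assignments. We can name a position by its owner, with $M=m$, or we can name position $k$ by $\min\{k,n+1\}$, with $M=n+1$. A name \emph{objects} to $\pi$ if it is the name of a faulty position.

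We need the following known codes.

\begin{fact}\label{fact:codes}
There are an absolute integer $C_0$ and an absolute constant $0<\delta<1$ such that the following exist, with deterministic polynomial time encoding and decoding.
\begin{enumerate}
\item For all $k'\ge C_0k$, a binary \emph{block code} of length $k'$ for $k$-bit messages that corrects $\delta k'$ errors~\cite{Jus72}.
\item A \emph{tree code}, which encodes a stream of bits online into one $C_0$-bit symbol per bit. For every $t$, its decoder recovers the first $t$ bits from any $t$ received symbols in which every suffix has at most a $\delta$ fraction of wrong symbols.
\end{enumerate}
\end{fact}

Tree codes are due to Schulman~\cite{Sch96}. The polynomial time version is Theorem~1.1 of Wang~\cite{Wang26} (see also~\cite{DO26}), and we need it only for the running time. The next two lemmas are standard and are proved in Appendix~\ref{app:standard}.

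\begin{lemma}\label{lem:johnson}
Choose $M$ codewords in $\Sigma^L$ independently and uniformly. With probability at least $1-M^2e^{-\eps^4L/8}$, every Hamming ball of radius $(1-\eps)\theta L$ contains at most $2/\eps^2$ of them.
\end{lemma}

\begin{lemma}\label{lem:cover}
Let $X\subseteq[I]$ and $\beta>0$. At most $|X|/\beta$ values $t\in[I]$ are the right end of an interval $[s,t]\subseteq[I]$ in which $X$ has density at least $\beta$.
\end{lemma}

\subsection{The Coding Scheme}

The scheme turns a simulation of short protocols into a simulation of long ones. We will apply the following theorem twice.

\begin{theorem}\label{thm:boost}
Fix $0<\eps\le1/20$ and integers $q\ge2$ and $C\ge1$. Let $M$ be sufficiently large in terms of these, and put
\[
\lambda=\ceil{\ln M},\qquad \Lambda=\lambda^5,\qquad b=\floor{\eps\Lambda/(2CC_0^2)}.
\]
Let $0<\tau\le1$. Suppose that a deterministic binary \emph{inner scheme} simulates every $b$-round protocol in $Cb$ rounds whenever at most $\tau b$ errors occur. Then for every $n\ge M-1$ there is a deterministic $q$-ary scheme that simulates every $n$-round protocol with $M$ names at error rate
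\[
\rho=\min\Big\{\frac{(1-15\eps)\theta}{H_M},\ \frac{\tau}{(\ln\ln M)^6}\Big\}.
\]
Its number of rounds $N$ does not depend on the protocol and satisfies $n\le N=O(Cn/\eps^2)$.
\end{theorem}

In the proof, asymptotic notation refers to $M\to\infty$. It may hide dependence on $\eps$, $q$ and $C$, but not on $m$, $n$ or $\tau$. The remaining parameters are
\begin{align*}
I&=\ceil{n/(\eps b)}, & r&=\ceil{1/\eps}, & J&=\lambda^3, & L&=\lambda^2,\\
\ell&=J\floor{2/\eps^2}, & h&=\ceil{\log_2(bH_{M^2})}, & P&=\Big\lfloor\frac{\eps\Lambda}{2h+1}\Big\rfloor, & \alpha&=\frac1{16(h+1)}.
\end{align*}
Thus $JL=\Lambda$, $b=\Theta(\Lambda)$, $h=\Theta(\ln\ln M)$ and $\alpha P=\Theta(\Lambda/h^2)$. Whenever bits are sent over the $q$-ary channel, any other received symbol is read as $0$.

\paragraph{The Pool Test}
Consider a collection of \emph{items}, each with at most one owner. Some owned items are \emph{active}, and each owner knows which of its items are active. A \emph{pool} is a tuple of at most $2^h$ items, with repetition allowed. It \emph{isolates} a set $A$ if exactly one of its entries lies in $A$. A pool is probed in $2h+1$ rounds.
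\begin{enumerate}
\item Every party other than the leader that owns an active entry sends the $h$-bit index of its first such entry.
\item The leader repeats the $h$ bits it received.
\item A party other than the leader that receives the index of an entry it owns sends $1$ if that entry is active, and $0$ otherwise.
\end{enumerate}
The probe is \emph{confirmed} if the index repeated by the leader belongs to an entry owned by another party, and the leader receives $1$ in step 3. A \emph{pool test} probes $P$ pools in turn. It is \emph{positive} if at least $\alpha P/2$ probes are confirmed.

\begin{lemma}\label{lem:pool}
Suppose that all parties agree on the pools and the owners, that the leader owns no active item, and that the test suffers at most $\alpha P/3$ errors. If no item is active, the test is negative. If at least $\alpha P$ pools isolate the set of active items, the test is positive.
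\end{lemma}
\begin{proof}
Consider a probe without errors. Step 2 is solo, so all parties agree on the repeated index. If it belongs to an entry owned by a party other than the leader, then step 3 is solo too. Hence the probe is confirmed exactly when the repeated index is that of an active entry. If the pool isolates the active items, step 1 is solo as well, and the leader repeats the index of the active entry. So at most $\alpha P/3$ probes are confirmed in the first case, and at least $2\alpha P/3$ in the second.
\end{proof}

\paragraph{The Table}
The public table has four parts:
\begin{itemize}
\item a codeword in $\Sigma^L$ for each of the $M$ names;
\item sets of names $F_{t,j}\subseteq[M]$, for $t\in[I]$ and $j\in[J]$;
\item $P$ \emph{list pools}, with entries in $[\ell]$;
\item for each $t\in[I]$, $P$ \emph{age pools}, with entries in $[M^2]$.
\end{itemize}
The properties required of it are stated in Lemma~\ref{lem:table} below.

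\paragraph{The Iterations}
The scheme is Algorithm~\ref{alg:main}. The leader holds a string $\pi$, initially empty, made of blocks of $b$ bits. Every other party holds an estimate of $\pi$, also initially empty, and acts on that estimate and on its own decoding of the list. Each stage has a fixed length, and a party listens unless it is told to send. A decoder that fails returns an arbitrary message.

\begin{algorithm}[ht]
\caption{Adaptive Coding Scheme for Many Parties}\label{alg:main}
\begin{algorithmic}[1]
\small
\For{$t=1$ to $I$}
\State \parbox[t]{0.9\linewidth}{\textbf{Objections.} Run $J$ trials of $L$ rounds each. In trial $j$, every party other than the leader that owns an objecting name in $F_{t,j}$ sends the codeword of its smallest such name. The leader adds to a new list for this iteration every name whose codeword is within distance $(1-\eps)\theta L$ of the received word.\strut}
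\State \parbox[t]{0.9\linewidth}{\textbf{List.} The leader pads the list with arbitrary names to length $\ell$ and sends it with a block code of length $\floor{\eps\Lambda}$.\strut}
\State \parbox[t]{0.9\linewidth}{\textbf{List test.} Run the pool test on the list pools. Item $i$ belongs to the owner, if any, of the $i$-th name on the list. It is active if that name objects.\strut}
\State \parbox[t]{0.9\linewidth}{\textbf{Age test.} Run the pool test on the age pools of iteration $t$. Item $a$ belongs to the owner of the position of age $a$, if there is one. It is active if that position is faulty.\strut}
\State \parbox[t]{0.9\linewidth}{\textbf{Extension.} Run the inner scheme on the $b$ levels of the tree below $\pi$. The leader's output is the \emph{candidate block}.\strut}
\State \parbox[t]{0.9\linewidth}{\textbf{Update.} If a test was positive, or the leader owns a faulty position, the leader deletes the last $r$ blocks of $\pi$ (all of them, if there are fewer). Otherwise it appends the candidate block.\strut}
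\State \parbox[t]{0.9\linewidth}{\textbf{Announcement.} The leader describes the update by $b+1$ bits and feeds them to the tree code. It sends the $b+1$ new symbols with a block code of length $\floor{\eps\Lambda}$. Every other party decodes the block code, decodes all updates so far from the tree code, and recomputes its estimate of $\pi$.\strut}
\EndFor
\State The leader sends the first $n$ bits of $\pi$ (padded with zeros if needed) with a block code of length $I\floor{\eps\Lambda}$. All parties output this string.
\end{algorithmic}
\end{algorithm}

The block codes exist for large $M$: the list has $O(\lambda^4)$ bits, $C_0^2(b+1)\le\floor{\eps\Lambda}$, and $n\le Ib$. The objections take $\Lambda$ rounds, and each of the other five communicating stages takes at most $\eps\Lambda$. Including the final broadcast,
\begin{equation}\label{eq:N}
n\le\Lambda I\le N\le(1+6\eps)\Lambda I .
\end{equation}
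Since $n\ge M-1\ge b$, this gives $N=O(Cn/\eps^2)$.

\paragraph{Good Tables}
We describe what the table must do without reference to any protocol. A \emph{history} is a sequence of $I$ operations on an initially empty string of positions. Each operation either deletes the last $rb$ positions (all, if there are fewer) or appends $b$ new ones. Each new position carries an arbitrary name in $[M]$ and is marked as faulty or not. The history is \emph{tame} if at most $I/h^3$ operations append a faulty position.

Just before operation $t$, let $K_t$ be the set of names of faulty positions, and let $A_t$ be the set of ages in $[M^2]$ of faulty positions. Let $\mu$ be the distribution on $[M^2]$ with $\mu(a)=1/(aH_{M^2})$.
\begin{itemize}
\item Step $t$ is \emph{dense} if $\mu(A_t)\ge2^{-h}$. A dense step is \emph{unlucky} if fewer than $\alpha P$ of its age pools isolate $A_t$.
\item Step $t$ is \emph{sparse} if it is not dense and $K_t\neq\emptyset$. A sparse step is \emph{unlucky} if $|F_{t,j}\cap K_t|=1$ for fewer than $(1-\eps)J/H_M$ values of $j$.
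\end{itemize}

\begin{lemma}\label{lem:table}
One can sample, in expected time polynomial in $M$ and $n$, a table that with probability $1-o(1)$ has the following properties.
\begin{enumerate}
\item[(a)] Every ball of radius $(1-\eps)\theta L$ contains the codewords of at most $2/\eps^2$ names.
\item[(b)] Every nonempty subset of $[\ell]$ is isolated by at least $\alpha P$ list pools.
\item[(c)] Every tame history has at most $2\eps I$ unlucky steps.
\end{enumerate}
\end{lemma}

We prove this in Section~\ref{sec:table}. Property (a) ensures that the list has at most $\ell$ names before padding. Property (c) holds for all tame histories at once, so it does not matter that the adversary knows the table.

\subsection{Analysis}

Fix a table as in Lemma~\ref{lem:table} and an execution with at most $\rho N$ errors. The leader's updates form a history. Put
\[
g=\min\{\tau b,\ \delta\floor{\eps\Lambda},\ \alpha P/3\}=\Omega(\tau\Lambda/h^2).
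\]
An iteration is \emph{heavy} if it contains more than $g$ errors. It is \emph{noisy} if it is heavy or if some party begins it with a wrong estimate of $\pi$. Otherwise it is \emph{quiet}.

\begin{lemma}\label{lem:noisy}
At most $I/h^3$ iterations are noisy.
\end{lemma}
\begin{proof}
By~\eqref{eq:N} and $\rho\le\tau/(\ln\ln M)^6$, at most $\rho N/g=O(I/h^4)$ iterations are heavy. Only the leader sends during an announcement, whatever the other parties believe. So in an iteration that is not heavy, every party recovers the $b+1$ new tree code symbols.

Suppose that heavy iterations have density below $\delta/2$ in every interval ending at $t$. Consider a suffix of the tree code symbols held by a party after iteration $t$, and say it meets $k$ announcements. If $k=1$, it has no wrong symbol, because iteration $t$ is not heavy. If $k\ge2$, it has at least $k(b+1)/2$ symbols, of which at most $\delta k(b+1)/2$ are wrong. By Fact~\ref{fact:codes}, every party begins iteration $t+1$ with the right estimate.

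By Lemma~\ref{lem:cover}, the number of noisy iterations is thus at most $1+2/\delta$ times the number of heavy ones. This is at most $I/h^3$ for large $M$.
\end{proof}

Call an iteration \emph{missed} if $\pi$ has a faulty position at its start and the leader nevertheless appends a block.

\begin{lemma}\label{lem:quiet}
In a quiet iteration the following hold.
\begin{enumerate}
\item Appending the candidate block creates no faulty position.
\item If $\pi$ has no faulty position, the leader appends.
\item If the iteration is missed, then it is unlucky or it contains at least $(1-\eps)^2\theta\Lambda/H_M$ errors.
\end{enumerate}
\end{lemma}
\begin{proof}
All parties know $\pi$, and the iteration has at most $g$ errors. So they all run the inner scheme on the same protocol, and it succeeds. This proves the first claim. They also all decode the list correctly. Hence Lemma~\ref{lem:pool} applies to both tests whenever the leader owns no faulty position. This proves the second claim.

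Now let iteration $t$ be missed and not unlucky. Then the leader owns no faulty position and both tests are negative. The step cannot be dense, since the age test would then be positive. So it is sparse. No name of $K_t$ is on the list, since otherwise the list test would be positive by property (b).

At least $(1-\eps)J/H_M$ trials have $|F_{t,j}\cap K_t|=1$. In each of them a single party sends, for all $L$ rounds, the codeword of a name in $K_t$. That name is not on the list, so the trial contains more than $(1-\eps)\theta L$ errors. Summing over these trials proves the third claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boost}]
Only noisy iterations append faulty positions, so the history is tame by Lemma~\ref{lem:noisy}. Let $Z$ be the number of missed iterations. By Lemmas~\ref{lem:table}(c), \ref{lem:noisy} and~\ref{lem:quiet},
\[
Z\ \le\ \frac I{h^3}+2\eps I+\frac{\rho NH_M}{(1-\eps)^2\theta\Lambda}
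\ \le\ \frac I{h^3}+2\eps I+\frac{(1-15\eps)(1+6\eps)}{(1-\eps)^2}\,I
\ \le\ \frac I{h^3}+(1-4\eps)I .
\]
The last step uses $(1+6\eps)/(1-\eps)^2\le1+9\eps$, which holds for $\eps\le1/20$.

Let $c$ be the number of initial blocks of $\pi$ that contain no faulty position, and let $d$ be the number of remaining blocks. Define the potential
\[
\Phi=\begin{cases}c&\text{if } d=0,\\ c-d/r-r&\text{if } d>0.\end{cases}
\]
It starts at $0$ and changes in an iteration as follows.
\begin{itemize}
\item If $d=0$ and the iteration is quiet, $\Phi$ rises by $1$, by Lemma~\ref{lem:quiet}.
\item If $d=0$ and the iteration is noisy, $\Phi$ falls by at most $r+1$.
\item If $d>0$ and the leader appends, the iteration is missed and $\Phi$ falls by $1/r$.
\item If $d>r$ and the leader deletes, $\Phi$ rises by $1$.
\item If $0<d\le r$ and the leader deletes, then $d$ becomes $0$ and $c$ falls by at most $r-d$. So $\Phi$ rises by at least $d\ge1$.
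\end{itemize}
Since $Z/r\le\eps I$, at the end we have
\[
c\ \ge\ \Phi\ \ge\ I-(r+2)\frac I{h^3}-Z-\frac Zr\ \ge\ 3\eps I-(r+3)\frac I{h^3}\ \ge\ \eps I
\]
for large $M$. Thus $cb\ge n$, and the leader holds the noiseless transcript. The final broadcast corrects $\delta I\floor{\eps\Lambda}=\Omega(N)$ errors. This exceeds $\rho N$ for large $M$, so every party outputs the transcript.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first build a moderately robust scheme for $k$-round protocols, where $k$ is large. Name positions by their index, so that $M=k+1$. Apply Theorem~\ref{thm:boost} with $\eps=1/20$, $q=2$ and $C=1$. As the inner scheme, simply run the protocol. This is correct when there are no errors, so we may take $\tau=1/(2b)\ge1/(2\lambda^5)$. For large $k$ the resulting error rate is at least $1/\ln^6k$. Hence there is an absolute integer $C_1$ with the following property.
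\begin{quote}
For all large $k$ and any number of parties, a deterministic binary scheme simulates every $k$-round protocol in $C_1k$ rounds whenever at most $k/\ln^6k$ errors occur.
\end{quote}
Here we have added idle rounds to make the length exactly $C_1k$.

Now assume $\eps\le1/20$. By using only part of the alphabet we may assume $q\le\ceil{1/\eps}$, which changes $\theta$ by a factor of at least $1-\eps$. Pad the protocol so that $n\ge m_0$; this multiplies $n$ by at most a constant depending on $\eps$. Use $M=\min\{m,n+1\}\ge m_0$ names.

Apply Theorem~\ref{thm:boost} with $C=C_1$, using the scheme above with $k=b$ as the inner scheme. Then $\tau=1/\ln^6b$, and for large $m_0$,
\[
\frac{\tau}{(\ln\ln M)^6}=\Omega\big((\ln\ln M)^{-12}\big)\ge\frac1{H_M}.
\]
So the error rate is $(1-15\eps)\theta/H_M\ge(1-16\eps)\theta/\ln m$. Rescaling $\eps$ gives the stated rate.

The two applications use one table each. For large $m_0$ both are good with probability at least $0.99$. The leader list decodes by trying all $M$ names, and all other steps take polynomial time by Fact~\ref{fact:codes}.
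\end{proof}

\section{One Table for All Adversaries}\label{sec:table}

In this section we prove Lemma~\ref{lem:table}. A \emph{random pool} from a distribution $\nu$ is drawn by choosing $j$ uniformly in $\{0,\dots,h\}$ and taking $2^j$ independent samples from $\nu$.

\begin{lemma}\label{lem:randompool}
Let $\nu(A)\ge2^{-h}$. The probability that fewer than $\alpha P$ of $P$ independent random pools from $\nu$ isolate $A$ is at most $e^{-\alpha P/2}$.
\end{lemma}
\begin{proof}
Write $a=\nu(A)$. If $a\ge1/4$, a pool of size $1$ isolates $A$ with probability at least $1/4$. Otherwise some $s=2^j$ with $j\le h$ has $1/4\le sa\le1/2$. A pool of that size isolates $A$ with probability $sa(1-a)^{s-1}\ge sa(1-sa)\ge3/16$. In both cases a random pool isolates $A$ with probability at least $3\alpha$, and the Chernoff bound applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:table}]
Make all choices independently. The codewords are uniform, and each $F_{t,j}$ is a harmonic subset of $[M]$. The list pools are random pools from the uniform distribution on $[\ell]$, and the age pools are random pools from $\mu$.

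Property (a) follows from Lemma~\ref{lem:johnson}, because $L=\lambda^2$. For (b), note that $\ell=O(\lambda^3)$ and $2^h\ge b\ge\ell$ for large $M$. By Lemma~\ref{lem:randompool}, (b) fails with probability at most $2^\ell e^{-\alpha P/2}=o(1)$. For (c), we bound the unlucky dense steps and the unlucky sparse steps by $\eps I$ each.

\smallskip
\emph{Dense steps.} The sequence $A_1,\dots,A_I$ does not depend on the names. To specify it, say for each operation whether it deletes, appends a block without faults, or appends a block with faults. In the last case also give the $b$ marks. So tame histories give rise to at most $3^I2^{bI/h^3}$ sequences.

For a fixed sequence, the dense steps are unlucky independently, each with probability at most $e^{-\alpha P/2}$. The probability that some sequence has at least $\eps I$ unlucky dense steps is therefore at most
\[
3^I\,2^{bI/h^3}\cdot2^I\cdot e^{-\eps I\alpha P/2}=e^{-\Omega(I\Lambda/h^2)},
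\]
because $b\le\Lambda$ and $\alpha P=\Theta(\Lambda/h^2)$.

\smallskip
\emph{Sparse steps.} Let $t_1<t_2<\cdots$ be the sparse steps of a history. Put $t_0=1$, so that $K_{t_0}=\emptyset$ and $t_0<t_1$. We claim that
\begin{equation}\label{eq:slow}
|K_{t_i}\setminus K_{t_{i-1}}|\le t_i-t_{i-1}.
\end{equation}
Write $\Delta=t_i-t_{i-1}$. If $\Delta b>M^2$, then $\Delta>M$ because $b\le M$, and the claim is trivial. Suppose that $\Delta b\le M^2$. Each name in $K_{t_i}\setminus K_{t_{i-1}}$ belongs to a faulty position appended by one of the last $\Delta$ operations. Such a position has age at most $\Delta b$, so it contributes at least $1/(\Delta bH_{M^2})$ to $\mu(A_{t_i})$. But $\mu(A_{t_i})<2^{-h}\le1/(bH_{M^2})$, so there are fewer than $\Delta$ such positions. This proves~\eqref{eq:slow}.

Along the sequence $K_{t_0},K_{t_1},\dots$, names therefore enter at most $I$ times in total, and hence leave at most $I$ times. Describe each of the $I$ steps by a marker saying whether it is sparse. For a sparse step, also write the names that entered or left since the previous set of the sequence. This description has at most $3I$ letters from an alphabet of size $M+2$. So there are at most $(M+3)^{3I}$ possibilities for the sparse steps and their sets $K_t$.

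Fix one possibility. By Lemma~\ref{lem:harmonic} and the Chernoff bound, its sparse steps are unlucky independently, each with probability at most $e^{-\eps^2J/(2H_M)}$. The probability that some history has at least $\eps I$ unlucky sparse steps is at most
\[
(M+3)^{3I}\cdot2^I\cdot e^{-\eps^3IJ/(2H_M)}=e^{-\Omega(I\lambda^2)},
\]
because $J/H_M=\Theta(\lambda^2)$ and $\ln(M+3)=O(\lambda)$.
\end{proof}

\section{Adaptivity with Shared Randomness}\label{sec:shared}

We now prove Theorem~\ref{thm:shared}, starting with the impossibility result. The adversary has two attacks. It can cut the victims off, paying mainly for the rounds in which the other parties speak. Or it can mute the victims, paying only for the remaining rounds.

\begin{proof}[Proof of the second part of Theorem~\ref{thm:shared}]
Independently draw uniform inputs, all coins, a victim set $K$, and uniform symbols $z_1,\dots,z_N$. Call the parties outside $K$ \emph{outsiders}. If exactly one outsider sends in round $t$, let $w_t$ be its symbol, and otherwise let $w_t=z_t$. In both attacks, listening outsiders receive $w_t$. Their views are therefore the same in both attacks, and do not depend on the inputs of $K$. Let $U$ be the set of rounds in which some outsider sends.

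In the first attack, listening victims receive $z_t$. Let $S_t$ be the set of parties in $[m]$ that would send in round $t$ if they had always received the symbols of $z$. This set is independent of $K$. Round $t$ can be solo only if $t\in U$ or $|S_t\cap K|=1$. A solo round is an error only if the symbol sent differs from $z_t$, which has probability $\theta$. By~\eqref{eq:victim}, the number of errors $X_1$ satisfies $\E[X_1]\le\theta(\E|U|+N/D)$.

In the second attack, listening victims also receive $w_t$. No round of $U$ is an error, because if it is solo then its symbol is $w_t$. Every other round is an error with probability at most $\theta$. So the number of errors $X_2$ satisfies $\E[X_2]\le\theta(N-\E|U|)$.

Thus $\E[X_1+X_2]\le(1+1/D)\theta N$. By Markov's inequality, $X_1+X_2\le(1+\eps)\theta N$ with probability at least $\eps/2-o(1)$. Hence one of the two attacks stays within the budget $(1+\eps)\theta N/2$ with probability at least $\eps/4-o(1)$. As before, the list of the first outsider contains the input with probability at most $m2^{-\ln^2m}=o(1)$. Following that attack as long as the budget permits causes failure with probability at least $\eps/5$.
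\end{proof}

For the coding scheme we turn errors into erasures by authentication, following Franklin et al.~\cite{FGOS13}. We use a tree code with input alphabet $\{0,1,\bot\}$, output alphabet of size $O_\eps(1)$ and distance $1-\eps$~\cite{Sch96}. This means that if two inputs of length $t$ first differ at position $s$, their encodings differ in at least a $1-\eps$ fraction of $[s,t]$.

\begin{proof}[Proof of the first part of Theorem~\ref{thm:shared}]
By rescaling $\eps$, it suffices to tolerate error rate $(1-3\eps)\theta/2$ for $\eps<1/3$. The scheme has $I=\ceil{(n+1)/\eps}$ iterations of two \emph{slots} each.

For every slot and every possible message, the shared string provides an independent uniform tag of $\kappa$ bits. A message is sent together with its tag, using a fixed code with the property in Lemma~\ref{lem:johnson}. There are $O_\eps(1)$ messages, so a slot needs $L=O_\eps(\kappa)$ rounds. A listener list decodes with radius $(1-\eps)\theta L$ and \emph{accepts} a message that appears on its list with the right tag.

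The leader holds a string $\pi$, initially empty. Another party \emph{knows} $\pi$ if exactly one sequence of past updates is consistent with the tree code symbols it has accepted. An iteration runs as follows.
\begin{enumerate}
\item If the owner of the node $\pi$ is not the leader and knows $\pi$, it sends its preferred bit in the first slot.
\item The leader's update is its own preferred bit if it owns the node $\pi$. Otherwise it is the bit accepted in the first slot, or $\bot$ if there is none. The leader appends the update to $\pi$ unless it is $\bot$. It feeds the update to the tree code and sends the new symbol in the second slot.
\end{enumerate}
Each party outputs the first $n$ bits of the longest $\pi$ it has ever known.

A \emph{forgery} occurs if some list contains a correctly tagged message that was not sent in that slot. Until the first forgery, the true sequence of updates is consistent with all accepted symbols. So a party that knows $\pi$ is right about it, and each slot has at most one sender. The tags of the unsent messages of a slot are independent of the lists in that slot. A forgery therefore occurs with probability at most $2I\cdot m\cdot(2/\eps^2)\cdot2^{-\kappa}$. This is at most $1/(mn)$ for a suitable $\kappa=O_\eps(\log(mn))$. Assume that no forgery occurs. Then $\pi$ never has a faulty position.

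Call a slot \emph{lost} if it contains more than $(1-\eps)\theta L$ errors. There are $2IL$ rounds, so at most $(1-3\eps)I/(1-\eps)$ slots are lost. A message sent in any other slot is accepted by all listeners.

Suppose that some party does not know $\pi$ after iteration $t$. Then a false sequence of updates, first wrong at some $s\le t$, is consistent with the symbols it accepted. So the second slot is lost in at least a $1-\eps$ fraction of the iterations in $[s,t]$. Call an iteration \emph{productive} if everyone knows $\pi$ at its start and its first slot is not lost. By Lemma~\ref{lem:cover}, the number of unproductive iterations is at most
\[
\frac{(1-3\eps)I}{(1-\eps)^2}\le(1-\eps)I .
\]
At least $n+1$ iterations are therefore productive, and each of them lengthens $\pi$. At the start of the last one, $|\pi|\ge n$ and everyone knows $\pi$. So all outputs are correct.

If one symbol can hold a message and its tag, let a slot be a single uncoded round, which is lost if it is an error. At most $(1-3\eps)I$ slots are then lost, and the same argument applies with $2I$ rounds.
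\end{proof}

\appendix

\section{Proofs of the Standard Lemmas}\label{app:standard}

\begin{proof}[Proof of Lemma~\ref{lem:johnson}]
This is the Johnson bound applied to a random code. By Hoeffding's inequality and $\theta\ge1/2$, two random words are at distance less than $(1-\eps^2/2)\theta L$ with probability at most $e^{-\eps^4L/8}$. Assume that no two codewords are this close.

Map the symbols to $q$ unit vectors with pairwise inner product $-1/(q-1)$. Map words to unit vectors by concatenating and dividing by $\sqrt L$. Words at distance $d$ then have inner product $1-d/(\theta L)$. Suppose that $k$ codewords lie in a ball of radius $(1-\eps)\theta L$, and let $v$ be the sum of their vectors. Its inner product with the center is at least $k\eps$. Hence $k^2\eps^2\le\|v\|^2\le k+k^2\eps^2/2$, which gives $k\le2/\eps^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Take the largest such $t$ and an interval $[s,t]$ for it, and repeat among the values below $s$. The chosen intervals are disjoint and cover all the values in question. The set $X$ has density at least $\beta$ in each, so their total length is at most $|X|/\beta$.
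\end{proof}

\end{document}
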